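\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\en}{\mathcal{E}}
\newcommand{\bt}{\mathbf{t}}

\title{Hyperbolisation of negatively curved 3-manifolds of slow growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete 3-manifold with curvature between $-b^2$ and $-1$ and injectivity radius bounded below, whose balls grow with an exponent uniformly less than $2$, is homotopy equivalent to a unique hyperbolic 3-manifold by a map lifting to a quasi-isometry. The exponent $2$ cannot be increased. Nothing is assumed about the topology, the pinching is arbitrary, and the quasi-isometry constant depends only on the bounds for curvature, injectivity radius and growth. The first of our two main theorems needs the growth condition at only one radius, and allows Margulis tubes, cusps and geometrically finite ends. The second is the corresponding result for Gromov hyperbolic spaces with spherical boundary; its cocompact case is Cannon's conjecture.
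\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Most of what is known about the shape of a hyperbolic 3-manifold of infinite volume comes from comparing it with a model. One builds a metric by hand and then proves that the hyperbolic metric differs from it by a bounded amount. For manifolds homotopy equivalent to a surface $S$, this was done by Minsky \cite{Mi} and Brock--Canary--Minsky \cite{BCM}. Ohshika and Soma \cite{OS} carried the programme over to geometric limits of such manifolds, whose fundamental groups may be infinitely generated and whose ends may be wild. They determined which of their models are realised, showed that the realisation is uniformly bi-Lipschitz, and deduced its uniqueness from McMullen's rigidity theorem \cite{Mc}.

All these results rest on the curve graph of $S$, and their constants depend on $\chi(S)$. Other constructions of infinitely generated Kleinian groups also need a topological bound: Brock--Minsky--Namazi--Souto \cite{BMNS} glue pieces from a finite list, and Cremaschi \cite{Cr} uses exhaustions by surfaces of bounded genus. It is natural to ask for a reason, independent of any surface, why a negatively curved model should be close to a hyperbolic manifold. Analytic methods, as in Hamenst\"adt--J\"ackel \cite{HJ}, give one when the curvature is already close to $-1$. For general pinching some hypothesis is necessary, since Pansu \cite{Pan} showed that there are homogeneous negatively curved metrics on $\mathbb{R}^3$ which are not quasi-isometric to $\hh^3$.

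In this paper we shall show that one condition suffices: \emph{the manifold should grow more slowly than $\hh^3$}. The condition concerns the manifold and not its universal cover, which always grows at least as fast as $\hh^3$. It gives the existence of a hyperbolic structure, a uniform comparison with the model, and rigidity. Pansu's examples show that the threshold is the right one.

Our method belongs to the approach to hyperbolisation through combinatorial modulus, which is due to Cannon \cite{Ca}. We use the uniformisation criterion of Bonk--Kleiner \cite{BK}, and we follow Bourdon--Kleiner \cite{BoK} in reducing it to a bound for curves of definite size. The closest earlier result is the recent proof of Cannon's conjecture by OpenAI \cite{O}, which is the case of a compact quotient. The general plan of refuting unbounded modulus by a limiting argument is, to our knowledge, also the plan of that work, although we use none of its results. The principle that two wide families of curves on a surface cannot cross is classical. Our way of treating such families as a measured lamination was suggested by Kahn's work on renormalisation \cite{Ka}. The new ingredient is Proposition \ref{main}, which turns a wide family into a lower bound, with the optimal exponent, for the growth of the quotient.

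\section{Main results}

In this section we state the results and outline their proofs. Manifolds are connected and oriented. A \emph{$K$-model map} is a homotopy equivalence from a Riemannian 3-manifold to a complete hyperbolic 3-manifold whose lift to the universal covers is a $(K,K)$-quasi-isometry. A subset of a manifold is \emph{convex} if its preimage in the universal cover is convex.

\begin{mtheorem}\label{A}
For any $b\geq 1$ and $\iota>0$ there is $c>0$, and for any $R\geq 1$ there is $K=K(b,\iota,R)$, with the following property. Let $N$ be a complete Riemannian 3-manifold with sectional curvature in $[-b^2,-1]$. Let $\Sigma\subset N_c$ be non-empty closed subsets of $N$, with $N_c$ convex, which satisfy the following conditions.
\begin{enumerate}[\rm (i)]
\item Each component of $N\setminus\Sigma$ has constant curvature.
\item The injectivity radius is at least $\iota$ at every point of $\Sigma$.
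\item For every $x\in\Sigma$, the set $N_c\cap B(x,R)$ can be covered by at most $c\,e^{2R}/R^4$ balls of radius $1$.
\end{enumerate}
Then $N$ admits a $K$-model map.
\end{mtheorem}

Thus $N$ may have any number of Margulis tubes, cusps and geometrically finite ends, provided that the metric has constant curvature there. The case $\Sigma=N$ gives the following.

\begin{mcorollary}\label{B}
Let $N$ be a complete Riemannian 3-manifold with sectional curvature in $[-b^2,-1]$ and injectivity radius at least $\iota>0$. Suppose that for some $A$ and some $v<2$,
\[ \operatorname{vol}B(x,r)\leq Ae^{vr}\qquad\text{for all } x\in N \text{ and } r>0. \]
Then there is a $K$-model map $f:N\to N'$, where $K$ depends only on $b,\iota,A$ and $v$. Any other model map from $N$ is homotopic to $f$ followed by an isometry. For every $v>2$, the existence statement is false.
\end{mcorollary}

Models built from blocks are usually negatively curved only in the coarse sense. The next theorem deals with this situation. We write $(\cdot|\cdot)_y$ for the Gromov product based at $y$.

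\begin{definition}\label{space}
A \emph{$\Lambda$-space} is a proper geodesic $\Lambda$-hyperbolic space $X$, whose Gromov boundary $Z$ is homeomorphic to $S^2$, such that for each $y\in X$ there is a metric $d_y$ on $Z$, with balls $B_y(\xi,r)$, satisfying the following.
\begin{enumerate}[\rm (i)]
\item $\Lambda^{-1}e^{-(\xi|\eta)_y}\leq d_y(\xi,\eta)\leq\Lambda e^{-(\xi|\eta)_y}$, and the diameter of $Z$ is at least $1/\Lambda$.
\item Every ball is covered by at most $\Lambda$ balls of half the radius.
\item Any two points of $B_y(\xi,r)$ are joined by a path in $B_y(\xi,\Lambda r)$, and any two points outside $B_y(\xi,r)$ are joined by a path outside $B_y(\xi,r/\Lambda)$.
\end{enumerate}
\end{definition}

\begin{mtheorem}\label{C}
For any $\Lambda\geq1$ there is $c>0$, and for any $R\geq1$ there is $K=K(\Lambda,R)$, with the following property. Let a group $\Gamma$ act isometrically on a $\Lambda$-space $X$ so that
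\[ \#\{g\in\Gamma: d(x,gx)\leq r\}\leq\Lambda e^{\Lambda r}\qquad\text{for all } x\in X \text{ and } r\geq0. \]
Suppose that every ball of radius $R$ in $X/\Gamma$ can be covered by at most $c\,e^{2R}/R^4$ balls of radius $1$. Then there are a homomorphism $\rho:\Gamma\to\operatorname{Isom}(\hh^3)$ with finite kernel and discrete image, and a $(K,K)$-quasi-isometry $F:X\to\hh^3$ with $d(F(gx),\rho(g)F(x))\leq K$ for all $g$ and $x$.
\end{mtheorem}

A suitably rescaled Cayley graph of a hyperbolic group with boundary $S^2$ is a $\Lambda$-space (see \cite{BK}), so Theorem \ref{C} contains the theorem of \cite{O}. The uniformity of $K$ gives information even for closed manifolds, where a hyperbolic metric is already known to exist.

\begin{mcorollary}\label{D}
A closed Riemannian 3-manifold with sectional curvature in $[-b^2,-1]$, injectivity radius at least $\iota$ and Heegaard genus at most $p$ admits a $K$-model map, where $K$ depends only on $b,\iota$ and $p$.
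\end{mcorollary}

\begin{remark}
Our model maps are homotopy equivalences. We do not prove that they can be deformed to bi-Lipschitz homeomorphisms, as those of \cite{BCM,OS} can.
\end{remark}

We now outline the proofs. By \cite{BK}, it is enough to bound the combinatorial modulus of curves of definite size on the sphere at infinity. If there is no bound, we choose a base point $y$ and a scale at which the modulus is nearly maximal, and obtain a random curve which is very unlikely to meet an independent translate of itself. In the limit, planarity forces these curves to be the fibres of a continuous map; we call them leaves. Each leaf passes through at least about $e^k$ balls of radius $e^{-k}$. If the quotient is small, many of these balls are equivalent under the group. If the pieces of leaves in equivalent balls were disjoint after translation, their moduli would add up and contradict maximality.

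The main difficulty is that these pieces may coincide. We shall show that when two translated leaves share a piece, one of them follows the other up to an end of the latter. This costs energy, and it bounds the effective multiplicity by a power of $k$. The argument is given in Section \ref{wide}. Section \ref{const} treats the regions of constant curvature, and Section \ref{proofs} completes the proofs.

\section{Preliminaries}

We write $C$ for constants, changing from line to line, which depend only on the fixed data: $\Lambda$, or $b$ and $\iota$, and in Section \ref{wide} also the constant $A$ introduced there. Further dependence is displayed, as in $C(a)$ or $C(k)$.

\subsection{Shadows}
Let $X$ be a $\Lambda$-space. For $y\in X$ and $\xi\in Z$, choose a geodesic ray $t\mapsto\xi_y(t)$ from $y$ to $\xi$. The \emph{shadow} of $z\in X$ is
\[ O_a(y,z)=\{\xi\in Z:(y|\xi)_z\leq a\}. \]
An isometry $g$ is $C$-bi-Lipschitz from $d_y$ to $d_{gy}$. The following standard facts come from approximating finitely many points by a tree.
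\begin{enumerate}[\rm (S1)]
\item $d_z\leq Ce^{d(y,z)}d_y$.
\item On $O_a(y,z)$, the metrics $d_z$ and $e^{d(y,z)}d_y$ agree up to a factor $C(a)$. If $\xi\in O_a(y,z)$, then $z$ is within distance $C(a)$ of $\xi_y(d(y,z))$.
\item Let $z=\xi_y(t)$. Then $B_y(\xi,ae^{-t})\subset O_{C(a)}(y,z)$ and $B_z(\xi,1/C)\subset O_C(y,z)$. There is a constant $r_0\in(0,1)$, depending only on $\Lambda$, such that $d_y(\xi,\eta)\geq e^{-t}$ implies $d_z(\xi,\eta)\geq4r_0$.
\end{enumerate}

\begin{lemma}\label{hadamard}
A complete simply connected Riemannian 3-manifold with sectional curvature in $[-b^2,-1]$ is a $\Lambda$-space, where $\Lambda$ depends only on $b$.
\end{lemma}

\begin{proof}
By Bourdon \cite{Bo}, $d_y=e^{-(\cdot|\cdot)_y}$ is a metric of diameter $1$. Comparison with constant curvature gives
\begin{equation}\label{angle}
\sin\tfrac12\angle_y(\xi,\eta)\leq d_y(\xi,\eta)\leq\bigl(\sin\tfrac12\angle_y(\xi,\eta)\bigr)^{1/b}.
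\end{equation}
Let $r\leq1$. The rays from $y$ to an $r/2$-separated subset of $B_y(\xi,r)$ give, at time $\log(1/r)+C$, a $1$-separated subset of a ball of bounded radius. Thus (ii) follows from volume comparison. For $z=\xi_y(t)$, the hemisphere $\{\eta:\angle_z(\xi,\eta)\leq\pi/2\}$ contains $B_y(\xi,e^{-t}/C)$ and lies in $B_y(\xi,Ce^{-t})$. Both it and its complement are discs, which gives (iii).
\end{proof}

\subsection{Flows}
For $y\in X$ and $0<\ve\leq1$, fix a maximal $\ve$-separated subset $V(y,\ve)$ of $(Z,d_y)$. A \emph{chain} is a sequence of distinct points of $V(y,\ve)$, called its vertices, whose steps have length at most $4\ve$. Its \emph{span} is the distance between its two ends. A \emph{flow} is a finite measure $P$ on the set of chains. We denote its mass by $|P|$, and define its density and energy by
\[ \theta_P(v)=P\{\alpha:v\in\alpha\},\qquad \en(P)=\sum_v\theta_P(v)^2. \]
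Replacing chains by subchains does not increase the density.

Let $M(y,\ve)$ be the least number $M\geq1$ such that $|P|^2\leq M\en(P)$ for every flow on chains of span at least $r_0$. Set
\[ M(\ve)=\sup\{M(y,\ve'):y\in X,\ \ve\leq\ve'\leq1\}. \]
By the Cauchy--Schwarz inequality, $M(y,\ve)\leq\#V(y,\ve)$. Hence $M(\ve)\leq C(\ve)$.

\begin{lemma}\label{transfer}
Let $a\geq1$ and $\ve'\geq\ve$. Let $\pi$ be a map from a finite set $W$ to $(Z,d_y)$ under which every ball of radius $\ve'$ has at most $a$ preimages. Let $P$ be a finite measure on sequences of distinct elements of $W$ whose images have steps at most $a\ve'$ and span at least $1/a$. Then, with the energy computed on $W$,
\[ |P|^2\leq C(a)\,\en(P)\sup\{M(z,\ve''):d(y,z)\leq C(a),\ \ve\leq\ve''\leq1\}. \]
\end{lemma}

\begin{proof}
We may assume that $\ve'$ is small in terms of $a$, since otherwise $\#W\leq C(a)$. Splitting $P$ into $C(a)$ parts, we may assume that all the initial points lie in a ball about a point $\xi$ whose radius is small in terms of $a$. Put $z=\xi_y(\log2a)$. By (S1) and (S3), the images of the sequences have $d_z$-span at least $3r_0$, and $d_z$-steps at most $\ve''=C(a)\ve'\leq r_0$. Send each $w\in W$ to a point of $V(z,\ve'')$ nearest to $\pi(w)$, and erase loops. We obtain chains of span at least $r_0$. The map $W\to V(z,\ve'')$ is at most $C(a)$-to-one, so the energy is multiplied by at most $C(a)$.
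\end{proof}

Let $\ve\leq s\leq1$, and let $P$ be a flow on $V(y,\ve)$ whose chains lie in $B_y(\xi,as)$ and have span at least $s/a$. By (S2) and (S3), the lemma applies at the point $\xi_y(\log(1/s))$ with $\ve'=\ve/s$. It gives
\begin{equation}\label{local}
|P|^2\leq C(a)M(\ve)\en(P).
\end{equation}
Here the supremum defining $M(\ve)$ may be restricted to base points within distance $C(a)$ of $\xi_y(\log(1/s))$.

\subsection{Uniformisation}
We use Theorem 11.1 of Bonk--Kleiner \cite{BK}, which says the following. Let $Z$ be a doubling, linearly locally connected metric 2-sphere, with a sequence of $K_0$-approximations whose mesh tends to $0$. Suppose that, for every ball $B$, the upper limit of the combinatorial $2$-moduli between $B$ and $Z\setminus2B$ is less than a fixed constant. Then $Z$ is quasisymmetric to the round sphere, with distortion depending only on the constants involved.

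\begin{prop}\label{uniform}
Let a group $\Gamma$ act isometrically on a $\Lambda$-space $X$, and suppose that $M(\ve)\leq M_0$ for all $\ve$. Then there are a homomorphism $\rho:\Gamma\to\operatorname{Isom}(\hh^3)$ and a $(K,K)$-quasi-isometry $F:X\to\hh^3$ with $d(F(gx),\rho(g)F(x))\leq K$, where $K$ depends only on $\Lambda$ and $M_0$. If the action is proper, then $\rho$ has finite kernel and discrete image.
\end{prop}

\begin{proof}
Fix $y$, join the points of $V(y,\ve)$ at distance at most $4\ve$, and attach to each vertex $v$ the ball $B_y(v,5\ve)$. By Definition \ref{space} (ii) and (iii), this is a $C$-approximation in the sense of \cite[\S4]{BK}. The combinatorial $2$-modulus between two sets of vertices is the minimum of $\sum_v w(v)^2$ over the weights $w\geq0$ whose sum along every chain joining them is at least $1$. By convex duality, it equals the maximum of $|P|^2/\en(P)$ over flows on these chains. For $\ve$ small compared with $r$, a chain joining the vertex sets associated with $B_y(\xi,r)$ and $Z\setminus B_y(\xi,2r)$ has a subchain of span at least $r/2$ in $B_y(\xi,3r)$. So (\ref{local}) bounds the modulus by $CM_0$, and we obtain a quasisymmetry $h:(Z,d_y)\to S^2$.

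Isometries of $X$ change cross-ratios on $Z$ by a factor at most $C$. Hence $h$ conjugates $\Gamma$ to a uniformly quasiconformal action. By the theorem of Sullivan \cite{Su} and Tukia \cite{Tu}, this action is conjugate to a M\"obius action $\rho$ by a quasiconformal map of controlled dilatation. Thus we may assume that $h$ is equivariant and quasi-M\"obius, with controlled distortion.

Since $Z$ is connected and has $d_x$-diameter at least $1/\Lambda$, every $x\in X$ is within distance $C$ of the three sides of an ideal triangle. Let $F(x)$ be the centre of the image of this triangle under $h$. This standard extension is a quasi-isometry, well defined up to bounded distance, with constants depending only on $\Lambda$ and the distortion of $h$; see Paulin \cite{Pau} and Bonk--Schramm \cite{BS}. It is therefore equivariant up to bounded distance. The last assertion follows because $F$ carries properness over to the action on $\hh^3$.
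\end{proof}

\section{Wide flows and the growth of the quotient}\label{wide}

This section is devoted to the following proposition.

\begin{prop}\label{main}
For any $\Lambda,A\geq1$ there are $c_0>0$ and $k_0$ with the following property. Fix $k\geq k_0$ and $Q$. For each $n$, let $\Gamma_n$ act isometrically on a $\Lambda$-space $X_n$, and let $P_n$ be a flow of mass $1$ on chains in $V(y_n,\ve_n)$ of span at least $r_0$. Let $M_n$ be the number $M(\ve_n)$ for $X_n$. Suppose that the following hold.
\begin{enumerate}[\rm (1)]
\item $M_n\to\infty$ and $M_n\en(P_n)\leq A$.
\item $\#\{g\in\Gamma_n:d(y_n,gy_n)\leq r\}\leq Ae^{Ar}$ for all $r\geq0$.
\item The points $v_{y_n}(k)$ with $\theta_{P_n}(v)>0$ lie in the $\Gamma_n$-orbits of at most $Q$ balls of radius $A$.
\end{enumerate}
Then $Q\geq c_0e^{2k}/k^4$.
\end{prop}

By (1) we have $\ve_n\to0$. We shall pass to subsequences freely, always take $n$ large, and often omit the index $n$. Distances on $Z$ refer to $d_y$ unless stated otherwise. We emphasise that the constants $C$ do not depend on $k$ or $Q$.

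\subsection{Normalisation}
Put $r_1=r_0/100$. Conditioning $P$ on an event of probability at least $1/C$, we may assume that all chains begin in $B_y(a_0,r_1/\Lambda)$ and end in $B_y(a_1,r_1/\Lambda)$, where $d_y(a_0,a_1)\geq r_0$. We write
\[ \ell(\xi)=d_y(\xi,\{a_0,a_1\}). \]
Joining the finitely many end points to $a_0$ and $a_1$, we obtain compact path-connected sets $D_0\subset B_y(a_0,r_1)$ and $D_1\subset B_y(a_1,r_1)$. Let $D=D_0\cup D_1$.

Join consecutive vertices of each chain by paths of diameter at most $C\ve$. Take a subpath $\bar\alpha$ which goes from $D_0$ to $D_1$ and meets $D$ only at its two ends, and replace the chain by the subchain $\alpha$ traversed by $\bar\alpha$. If one subchain arises several times, we keep one path for it. Now let $\theta=\theta_P$, and attach to each chain the measure
\[ \mu_\alpha=M_n\sum_{v\in\alpha}\theta(v)\,\delta_v. \]
The mean of its total mass is $M_n\en(P)\leq C$. Condition $P$ on the event that this mass is at most twice its mean, and recompute $\theta$ and $\mu_\alpha$. The density at most doubles, so we have arranged that
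\begin{equation}\label{mass}
\en(P)\leq C/M_n,\qquad \mu_\alpha(Z)\leq C\ \text{ for every chain $\alpha$ of $P$}.
\end{equation}
Condition (3) is preserved by these operations.

\begin{lemma}\label{small}
\begin{enumerate}[\rm (i)]
\item If $\ve\leq s\leq1/2$, then $P\{\alpha:\bar\alpha\text{ meets }B_y(\xi,s)\}\leq C/\sqrt{\log(1/s)}$ for every $\xi$.
\item If $g\in\Gamma$ and $d(y,gy)\leq3k$, then for independent chains $\alpha,\alpha'$ the probability that $\bar\alpha'$ meets $g\bar\alpha$ is at most $C(k)/M_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be the probability in (i). For each integer $m$ with $Cs\leq4^{-m}\leq r_1$, every chain in question has a subchain of span at least $4^{-m}/2$ in the annulus $\{4^{-m}\leq d_y(\xi,\cdot)\leq2\cdot4^{-m}\}$. By (\ref{local}), $p^2$ is at most $CM_n$ times the sum of $\theta^2$ over this annulus. The annuli are disjoint, so summing over $m$ proves (i).

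In (ii), the map $g$ is $C(k)$-bi-Lipschitz by (S1). If the paths meet, there are $v\in\alpha'$ and $w\in\alpha$ with $d_y(v,gw)\leq C(k)\ve$. Each vertex belongs to at most $C(k)$ such pairs. The sum of $\theta(v)\theta(w)$ over them is therefore at most $C(k)\en(P)$.
\end{proof}

\subsection{Equivalent balls}
Let $\tau\in(0,1)$ be a small constant to be fixed shortly, and put $s=\tau e^{-k}$. Choose a maximal $s$-separated subset $\{\xi_i\}$ of the set of vertices with $\theta>0$ and $\ell\geq10r_1$. Let $B_i$ be the closed ball of radius $s$ about $\xi_i$, and let $x_i$ be the point at time $k$ on the ray from $y$ to $\xi_i$. Every chain crosses the region $\{10r_1\leq d_y(a_0,\cdot)\leq40r_1\}$, and hence meets at least $e^k/C$ of the $B_i$.

By (3), there are $\gamma_i\in\Gamma$ such that $\gamma_ix_i$ lies in one of the $Q$ balls. Divide the indices into at most $C(\tau)Q$ \emph{classes}, so that within a class this ball is the same, with centre $x$ say, and the points $\gamma_i\xi_i$ are within $d_x$-distance $\tau$ of each other. For $i$ and $j$ in the same class, put
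\[ g_{ji}=\gamma_j^{-1}\gamma_i. \]
Whenever two indices occur together below, they belong to the same class. We have $d(g_{ji}x_i,x_j)\leq2A$, and so $d(y,g_{ji}y)\leq3k$ if $k_0$ is large. By (S1), the set $g_{ji}(4B_i)$ lies within $d_{x_j}$-distance $C\tau$ of $\xi_j$. By (S2) and (S3), we can fix $\tau$, depending only on $\Lambda$ and $A$, so that
\begin{equation}\label{window}
g_{ji}(4B_i)\subset B_y(\xi_j,e^{-k})\subset\{\ell\geq9r_1\}.
\end{equation}

\begin{lemma}\label{shadow}
There is a constant $a_*$ such that the shadow $S_{ij}=O_{a_*}(y,g_{ij}y)$ contains $g_{ij}\{\ell\leq5r_1\}$. For fixed $i$ and any $a$, no point belongs to $O_a(y,g_{ij}y)$ for more than $C(a)k$ indices $j$.
\end{lemma}

\begin{proof}
Put $g=g_{ji}$, and let $\ell(\eta)\leq5r_1$. We must bound $(y|g^{-1}\eta)_{g^{-1}y}=(gy|\eta)_y$. Since $d(y,x_j)=k$ and $d(gy,x_j)\leq k+2A$, we have
\[ (gy|x_j)_y\geq\tfrac12d(y,gy)-A\geq\tfrac12(gy|\eta)_y-C. \]
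By hyperbolicity, $(\eta|x_j)_y\geq\frac12(gy|\eta)_y-C$. On the other hand, $(\eta|x_j)_y\leq C$ because $d_y(\eta,\xi_j)\geq5r_1$. This proves the first assertion.

If $\xi\in O_a(y,g_{ij}y)$, then $g_{ij}y$ is within distance $C(a)$ of the segment $\xi_y([0,3k])$. By (2), at most $C(a)k$ elements of $\Gamma$ have this property. By (\ref{window}) and the separation of the $\xi_j$, the map $j\mapsto g_{ij}$ is at most $C$-to-one.
\end{proof}

\subsection{The limit leaves}
We may assume that the indices and their classes do not depend on $n$, and that the numbers $d(y,g_{ji}y)$ converge. By Gromov's compactness theorem, the spaces $(Z_n,d_{y_n})$ embed isometrically in one compact metric space, where they converge to a compact set $Z_\infty$. We may also assume that the points $a_0,a_1,\xi_i$, the closures of the $S_{ij}$, and the $C(k)$-bi-Lipschitz maps $g_{ji}$ converge. We keep the same symbols for the limits, and $B_i$ again denotes the closed ball of radius $s$ about $\xi_i$. Then $g_{ji}(3B_i)\subset\{\ell\geq9r_1\}$ in $Z_\infty$. A sequence converging to a point of $S_{ij}$ eventually lies in $O_{a_*+C}(y,g_{ij}y)$. Hence Lemma \ref{shadow} gives
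\begin{equation}\label{mult}
\sum_j\mathbf 1_{S_{ij}}\leq Ck\quad\text{on $Z_\infty$, for every $i$}.
\end{equation}

For $\xi,\eta\in Z_n\setminus D$, define
\[ \Delta_n(\xi,\eta)=\inf_\sigma P_n\{\alpha:\bar\alpha\text{ meets }\sigma\}, \]
where $\sigma$ runs over the paths from $\xi$ to $\eta$ in $Z_n\setminus D$, and the value is $1$ if there is no such path. This satisfies the triangle inequality. By Definition \ref{space} (iii) and Lemma \ref{small} (i), it is uniformly small on pairs of close points of $\{\ell\geq3r_1/2\}$ when $n$ is large. By the Ascoli argument, a subsequence of the $\Delta_n$ converges to a continuous pseudometric $\Delta$ on
\[ Y=\{\xi\in Z_\infty:\ell(\xi)\geq2r_1\}, \]
in the sense that $\Delta_n(\xi_n,\eta_n)\to\Delta(\xi,\eta)$ whenever $\xi_n\to\xi\in Y$ and $\eta_n\to\eta\in Y$. Let $T$ be the associated compact metric space, and let $u:Y\to T$ be the quotient map.

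By (\ref{mass}), the random pairs $(\bar\alpha,\mu_\alpha)$ take values in a compact metrisable space, with the Hausdorff topology on sets and the weak topology on measures. We pass to a subsequence converging in law. By Skorokhod's representation theorem, there are random chains $\alpha_n(\omega)$ with laws $P_n$, defined on one standard probability space $\Omega$, such that these pairs converge almost surely to a pair $(L(\omega),\mu(\omega))$. We call $L(\omega)$ a \emph{leaf}. It meets $\{\ell\leq r_1\}$, and it meets at least $e^k/C$ of the $B_i$.

By Lemma \ref{small} (ii), after passing to a further subsequence we have, for almost every $\omega$ and every $g=g_{ji}$,
\[ P_n\{\alpha:\bar\alpha\text{ meets }g\bar\alpha_n(\omega)\}\to0. \]
For such $\omega$, the definition of $\Delta_n$ gives the following.
\begin{enumerate}
\item[$(*)$] If two points are joined by a subpath of $g\bar\alpha_n(\omega)$ avoiding $D$, and they converge along a subsequence to $\xi,\eta\in Y$, then $u(\xi)=u(\eta)$.
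\end{enumerate}
Taking $g=g_{ii}$, the identity, we see that $u$ takes a single value $t(\omega)$ on $L(\omega)\cap Y$. The next lemma is the only place in this section where planarity is used.

\begin{lemma}\label{fibre}
For almost every $\omega$, we have $L(\omega)\cap Y=u^{-1}(t(\omega))$.
\end{lemma}

\begin{proof}
Suppose not. Since $Y$ is separable, there are $\xi\in Y$ and $0<r<r_1/(4\Lambda)$ such that the event
\[ \Omega'=\{\omega: d(\xi,L(\omega))>2\Lambda r,\ \ t(\omega)\in u(Y\cap\bar B(\xi,r))\} \]
has positive probability. Choose points of $Z_n$ converging to $\xi$. Let $G_n$ be the path component of the chosen point in the ball of radius $2\Lambda r$ about it. It contains the concentric ball of radius $2r$, and it misses $D$.

For each chain $\alpha$, choose if possible a path $\sigma_n(\alpha)$ in $Z_n\setminus D$ from $G_n$ to $\bar\alpha$, stopped when it first meets $\bar\alpha$, whose probability of being met by a random path of $P_n$ is minimal up to $1/n$. For $\omega\in\Omega'$, the path $\bar\alpha_n(\omega)$ eventually misses $G_n$, the path $\sigma_n(\alpha_n(\omega))$ eventually exists, and this probability tends to $0$.

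Take three independent samples from $\Omega'$, giving paths $\bar\alpha^1,\bar\alpha^2,\bar\alpha^3$ and $\sigma^1,\sigma^2,\sigma^3$. With probability tending to $1$, the $\bar\alpha^m$ miss $G_n$, they are pairwise disjoint by Lemma \ref{small} (ii), and $\sigma^m$ misses $\bar\alpha^{m'}$ for $m\neq m'$. Let $G'$ be the union of $G_n$ and the three $\sigma^m$ without their terminal points. Then $D_0,D_1,G'$ and the three $\bar\alpha^m$ without their ends are six disjoint path-connected sets. Each of the first three is attached to each of the last three at the end of a path. Thus the sphere $Z_n$ contains a graph having $K_{3,3}$ as a minor, which is impossible.
\end{proof}

We discard a null set of $\Omega$ so that all the statements above hold for every $\omega$. Let $\lambda$ be the law of $t(\omega)$, and disintegrate the probability measure over $\lambda$. There is a Borel set $T_0\subset T$ of full measure such that, for $t\in T_0$, the conditional measure is carried by $\{\omega:t(\omega)=t\}$. Let $\mu_t$ be the conditional mean of $\mu(\omega)$; its mass is at most $C$. We say that $t\in T_0$ \emph{escapes} under $g=g_{ji}$ if $gL(\omega)$ meets $\{\ell<3r_1\}$ for conditionally almost every $\omega$ over $t$.

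\begin{lemma}\label{alternative}
Let $t,t'\in T_0$ and $g=g_{ji}$. Suppose that there is $\xi\in u^{-1}(t)$ with $g\xi\in u^{-1}(t')$. Then $t$ escapes under $g$, or $t'$ escapes under $g^{-1}$.
\end{lemma}

\begin{proof}
If $t$ does not escape, there is $\omega$ over $t$ with $gL(\omega)\subset\{\ell\geq3r_1\}$. Then $g\bar\alpha_n(\omega)$ eventually avoids $D$. Since $\xi\in L(\omega)$ by Lemma \ref{fibre}, it follows from $(*)$ that $u=t'$ on all of $gL(\omega)$. By Lemma \ref{fibre} again, $gL(\omega)\subset L(\omega')$ for every $\omega'$ over $t'$. So $g^{-1}L(\omega')$ contains $L(\omega)$, which meets $\{\ell\leq r_1\}$.
\end{proof}

\subsection{Adding disjoint pieces}
The next lemma expresses the near maximality of $P_n$ in the limit.

\begin{lemma}\label{add}
Let $x$ denote either $y$ or one of the $x_j$, and let $a\geq1$ and $h\geq0$. For $q$ in a finite set, let $g_q$ be one of the $g_{ji}$, with $|d(y,g_q^{-1}x)-h|\leq a$. Let $E_q\subset T_0$ be Borel, and let $S_q,S'_q\subset Z_\infty$ be closed, with the $S'_q$ pairwise disjoint. Suppose that for almost every $\omega$ over $E_q$ there are, for all large $n$, subchains $\beta_n$ of $\alpha_n(\omega)$ with the following properties.
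\begin{enumerate}[\rm (a)]
\item $\beta_n\subset O_a(y,g_q^{-1}x)$, and $g_q\beta_n$ has $d_x$-span at least $1/a$.
\item The $\beta_n$ accumulate only on $S_q$, and the $g_q\beta_n$ only on $S'_q$.
\end{enumerate}
Then
\[ \Bigl(\sum_q\lambda(E_q)\Bigr)^2\leq C(a)\sum_q\int_{E_q}\mu_t(S_q)\,d\lambda(t). \]
\end{lemma}

\begin{proof}
Denote the closed $\zeta$-neighbourhood of a set $S$ by $S^\zeta$, and take $\zeta$ so small that the $(S'_q)^\zeta$ are disjoint. Let $\Omega_{q,n}$ be the event that $t(\omega)\in E_q$ and that $\alpha_n(\omega)$ has a subchain $\beta$ satisfying (a), with $\beta\subset S_q^\zeta$ and $g_q\beta\subset(S'_q)^\zeta$. Its probability tends to $\lambda(E_q)$. Choosing one such subchain in each chain, we obtain a flow whose mass is the probability of $\Omega_{q,n}$. Its density $\theta_q$ is at most $\theta$, so
\[ M_n\sum_v\theta_q(v)^2\leq M_n\sum_v\theta_q(v)\theta(v)\leq\int_{\Omega_{q,n}}\mu_{\alpha_n(\omega)}(S_q^\zeta)\,d\omega. \]

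Let $W$ be the disjoint union of the supports of the $\theta_q$, and map its $q$-th part to $Z_n$ by $g_q$. Put $\ve'=e^h\ve$. By (S2), the image of each part is $\ve'/C(a)$-separated for $d_x$, and the images of the subchains have $d_x$-steps at most $C(a)\ve'$. The images of different parts stay a definite distance apart as $n\to\infty$, whereas $\ve'\to0$. Thus Lemma \ref{transfer} applies at $x$ to the sum of our flows, with a constant independent of the number of parts, and its supremum is at most $M_n$. Let $n\to\infty$, using the upper semicontinuity of the measure of a closed set and (\ref{mass}). Then let $\zeta\to0$.
\end{proof}

\subsection{Counting}
\begin{proof}[Proof of Proposition \ref{main}]
Put $T_i=u(B_i)\cap T_0$. Each $t\in T_0$ belongs to at least $e^k/C$ of the $T_i$. Choose Borel maps $p_i:T_i\to B_i$ with $u(p_i(t))=t$. By Lemma \ref{fibre}, $p_i(t)$ lies on every leaf over $t$. For $i$ in a class $J$, define
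\[ \Phi_i:T_i\to T^J,\qquad \Phi_i(t)=\bigl(u(g_{ji}p_i(t))\bigr)_{j\in J}. \]
The $i$-th coordinate of $\Phi_i(t)$ is $t$, so $\Phi_i$ is a Borel isomorphism onto a Borel set. On the disjoint union of the $T^J$, let $\nu_i$ be the image of $\lambda|_{T_i}$ under $\Phi_i$, and let $\nu=\sum_i\nu_i$. Let $f_i$ be a version of $d\nu_i/d\nu$ vanishing outside $\Phi_i(T_i)$.

Suppose that $f_i$ and $f_j$ are both positive at $\bt=(t_m)_{m\in J}$, with $i\neq j$. Then $\bt=\Phi_i(t_i)=\Phi_j(t_j)$. We write $i\to j$ at $\bt$ if $t_i$ escapes under $g_{ji}$. By Lemma \ref{alternative}, at least one of $i\to j$ and $j\to i$ holds.

\smallskip
\emph{Step 1: escaping is seldom cheap.}
Let $\delta>0$. Call $t'\in T_0$ \emph{bad} if there are $i\neq j$ such that $t'\in T_j$ and, at $\bt=\Phi_j(t')$,
\begin{equation}\label{bad}
f_i\geq f_j/2>0,\qquad i\to j,\qquad \mu_{t_i}(S_{ij})\leq\delta.
\end{equation}
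We claim that the set of bad points has measure at most $Ck\delta$.

By inner regularity, it suffices to bound $\sum\lambda(F_{ij})$, where the $F_{ij}\subset T_j$ are pairwise disjoint compact sets such that (\ref{bad}) holds on $\Phi_j(F_{ij})$. Put $E_{ij}=\Phi_i^{-1}(\Phi_j(F_{ij}))$. The first condition in (\ref{bad}) gives $\lambda(E_{ij})\geq\lambda(F_{ij})/2$.

Let $t\in E_{ij}$ and $g=g_{ji}$, and let $\omega$ lie over $t$ with $gL(\omega)$ meeting $\{\ell<3r_1\}$. Choose vertices $v_n$ of $\alpha_n(\omega)$ converging to $p_i(t)$. Then $\ell(gv_n)>8r_1$, whereas some vertex $w$ of $\alpha_n(\omega)$ has $\ell(gw)<3r_1$. Follow the chain from $v_n$ towards $w$, stopping at the first vertex where $\ell\circ g<3r_1$. Let $\beta_n$ be the part of this subchain after the last vertex where $\ell\circ g>4r_1$.

The span of $g\beta_n$ is at least $r_1/2$, and $\beta_n\subset S_{ij}$ by Lemma \ref{shadow}. The image under $g$ of the path from $v_n$ to the end of $\beta_n$ avoids $D$. By $(*)$, every accumulation point of the $g\beta_n$ has the same image under $u$ as $gp_i(t)$, and so belongs to $u^{-1}(F_{ij})$. These closed sets are pairwise disjoint.

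Sort the pairs $(i,j)$ according to the integer part $h$ of $\lim d(y,g_{ij}y)$, which takes at most $3k+1$ values. For the pairs with a given $h$, Lemma \ref{add} with $x=y$ gives
\[ \Bigl(\sum\lambda(E_{ij})\Bigr)^2\leq C\delta\sum\lambda(E_{ij}). \]
Dividing, and summing over $h$, we obtain the claim. We now fix $\delta=1/(Ck)$ so that the bad set has measure at most $1/2$.

\smallskip
\emph{Step 2: few comparable densities overlap.}
Define $f'_i(\bt)$ to be $0$ if $t_i$ is bad, and $f_i(\bt)$ otherwise. Then
\begin{equation}\label{flux}
\int\sum_if'_i\,d\nu=\sum_i\lambda\{t\in T_i:t\text{ is not bad}\}\geq e^k/C.
\end{equation}
Fix $\bt$ and $r>0$, and consider the indices with $r/2<f'_i(\bt)\leq r$. If $i\to j$ for two of them, then $\mu_{t_i}(S_{ij})>\delta$, because $t_j$ is not bad. By (\ref{mult}), $\sum_j\mu_{t_i}(S_{ij})\leq Ck$. So each of these indices has at most $Ck/\delta\leq Ck^2$ arrows to the others. Every two of them are joined by an arrow, so there are at most $Ck^2$ of them. Summing over the dyadic values of $r$, we get
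\[ \sum_if'_i\leq Ck^2\max_if'_i. \]
Let $U_i$ be the set where $i$ is the first index at which this maximum is attained and the maximum is positive. The $U_i$ are disjoint. By (\ref{flux}), after replacing them with large compact subsets, we have
\begin{equation}\label{lower}
\sum_i\nu_i(U_i)\geq\frac{e^k}{Ck^2}.
\end{equation}

\smallskip
\emph{Step 3: the selected pieces add up.}
Fix a class $J$ and $m\in J$. For $i\in J$, put $E_i=\Phi_i^{-1}(U_i)$ and
\[ S'_i=\bigl\{g_{mi}\xi:\ \xi\in3B_i,\ (u(g_{ji}\xi))_{j\in J}\in U_i\bigr\}. \]
These sets are closed. They are disjoint, since $\eta\in S'_i$ implies $(u(g_{jm}\eta))_{j\in J}\in U_i$.

For $\omega$ over $t\in E_i$, start at vertices of $\alpha_n(\omega)$ converging to $p_i(t)$, and follow the chain until it has first moved a distance at least $s$. This gives subchains $\beta_n\subset3B_i$. By (\ref{window}) and $(*)$, applied to each $g_{ji}$, the $g_{mi}\beta_n$ accumulate only on $S'_i$. Since $g_{mi}^{-1}x_m$ is within distance $2A$ of $x_i$, the facts (S2) and (S3) give condition (a) of Lemma \ref{add}, with $x=x_m$, $h=k$ and $a=C$. Therefore
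\[ \sum_{i\in J}\nu_i(U_i)\leq C\Bigl(\sum_{i\in J}\int\mu_t(3B_i)\,d\lambda(t)\Bigr)^{1/2}. \]
There are at most $CQ$ classes, the balls $3B_i$ have overlap at most $C$, and $\mu_t$ has mass at most $C$. Summing over the classes by the Cauchy--Schwarz inequality, we obtain $\sum_i\nu_i(U_i)\leq C\sqrt Q$. Together with (\ref{lower}), this proves the proposition.
\end{proof}

\section{Regions of constant curvature}\label{const}

Condition (2) of Proposition \ref{main} fails deep in the thin part, and a geometrically finite end grows as fast as $\hh^3$. We shall show that neither matters when the curvature is constant there.

Let $X$ be as in Lemma \ref{hadamard}, and let $\tilde\Sigma\subset X$ be a non-empty closed set outside which the curvature is locally constant. Suppose that a segment $\xi_y([0,t])$ stays at distance at least $1$ from $\tilde\Sigma$. Its open $1$-neighbourhood is convex and has constant curvature $-\kappa^2$, where $\kappa\in[1,b]$ is determined by $y$. It is therefore isometric to the $1$-neighbourhood of a segment in the model space. Comparing rays there, we obtain
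\begin{equation}\label{round}
\begin{aligned}
\angle_y(\xi,\eta)\leq e^{-\kappa t}/C&\ \Longrightarrow\ d_y(\xi,\eta)\leq Ce^{-t},\\
d_y(\xi,\eta)\leq ae^{-t}&\ \Longrightarrow\ \angle_y(\xi,\eta)\leq C(a)e^{-\kappa t}.
\end{aligned}
\end{equation}
Indeed, in the first case the two rays are within distance $1/2$ up to time $t$. In the second they are so up to time $t-C(a)$.

\begin{lemma}\label{thick}
$M(\ve)\leq C\sup\{M(z,\ve'):d(z,\tilde\Sigma)\leq C,\ \ve\leq\ve'\leq1\}$.
\end{lemma}

\begin{proof}
Denote the supremum by $M'$. Since it does not increase with $\ve$, it suffices to bound $M(y,\ve)$ for $d(y,\tilde\Sigma)>1$. For $v\in V(y,\ve)$, let $t(v)$ be the largest $t\leq\log(1/\ve)$ such that $v_y([0,t])$ stays at distance at least $1$ from $\tilde\Sigma$, and put $r(v)=e^{-t(v)}$.

In the unit tangent sphere at $y$, consider the discs of radius $r(v)^\kappa/C$ about the directions of the $v$, for a large $C$. Select a disjoint family of them greedily, in order of decreasing radius, and let $W$ be the set of selected vertices. Comparing areas gives $\sum_{w\in W}r(w)^{2\kappa}\leq C$. By (\ref{round}), every vertex $v$ lies in $B_y(w,Cr(w))$ for some $w=w(v)\in W$.

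Let $P$ be a flow on chains of span at least $r_0$. Cut each chain into consecutive pieces as follows. A piece beginning at $v$ is labelled $w=w(v)$, and it ends at the first vertex at distance at least $r(w)$ from $v$. An unfinished last piece is kept if its span is at least $r_0/2$, and is discarded otherwise. A piece labelled $w$ lies in $B_y(w,Cr(w))$ and has span at least $r_0r(w)/2$. By (\ref{round}), it subtends an angle at most $Cr(w)^\kappa$ at $y$. The pieces of one chain together have span at least $r_0/2$. So by (\ref{angle}), the sum of $r(w)^\kappa$ over them is at least $1/C$.

Let $P_w$ be the flow of the pieces labelled $w$. A vertex of a chain lies in at most two of its pieces, so $\sum_w\en(P_w)\leq4\en(P)$. Moreover $|P_w|^2\leq CM'\en(P_w)$. If $r(w)=\ve$, this holds because at most $C$ vertices are involved. Otherwise $w_y(t(w))$ is at distance $1$ from $\tilde\Sigma$, and it follows from (\ref{local}) and the sentence after it. Therefore
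\[ |P|\leq C\sum_wr(w)^\kappa|P_w|\leq C\Bigl(\sum_wr(w)^{2\kappa}\Bigr)^{1/2}\Bigl(M'\sum_w\en(P_w)\Bigr)^{1/2}\leq C\sqrt{M'\en(P)}.\qedhere \]
\end{proof}

\begin{lemma}\label{flare}
Let $z=\xi_y(k)$ and $\ve\leq e^{-k}$. Suppose that every ray from $z$ to a point of $B=B_y(\xi,3e^{-k})$ stays at distance at least $1$ from $\tilde\Sigma$. Then $|P|^2\leq C\en(P)$ for every flow $P$ on $V(y,\ve)$ whose chains lie in $B$ and have span at least $e^{-k}$.
\end{lemma}

\begin{proof}
Put $\ve'=e^k\ve$. For the metric $d_z$, the vertices in $B$ are $\ve'/C$-separated, the steps are at most $C\ve'$, and the spans are at least $1/C$. Apply (\ref{round}) with base point $z$, and put $\phi=(\ve')^\kappa$. Distinct vertices make an angle at least $\phi/C$ at $z$, and consecutive vertices make an angle at most $C\phi$. Thus $B$ contains at most $C\phi^{-2}$ vertices, and by (\ref{angle}) each chain has at least $\phi^{-1}/C$ of them. Hence
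\[ \phi^{-1}|P|\leq C\sum_v\theta_P(v)\leq C\phi^{-1}\sqrt{\en(P)}.\qedhere \]
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{Proof of Theorem \ref{C}}
Take $c_0$ and $k_0$ from Proposition \ref{main} with $A=\max\{\Lambda,2\}$. Choose $c<c_0$ so small that $ce^{2R}/R^4<1$ for $1\leq R\leq k_0$. The hypothesis can then hold only if $R>k_0$. Fix such an $R$. By Proposition \ref{uniform}, it suffices to bound $M(\ve)$ uniformly in $\ve$ and in the actions satisfying the hypothesis.

Suppose that there is no bound. Given $\ve$, choose $y$ and $\ve'\geq\ve$ with $M(y,\ve')\geq M(\ve)/2$; then also $M(y,\ve')\geq M(\ve')/2$. Taking extremal flows, we obtain a sequence satisfying (1) of Proposition \ref{main}. Conditions (2) and (3) hold by hypothesis, with $k=R$ and $Q=ce^{2R}/R^4$. This contradicts $c<c_0$. \qed

\subsection{Proof of Theorem \ref{A}}
Write $N=X/\Gamma$, and let $\tilde\Sigma$ and $\tilde N_c$ be the preimages of $\Sigma$ and $N_c$. By Lemma \ref{hadamard}, $X$ is a $\Lambda$-space. Taking $c$ small, we may assume as before that $R$ exceeds any given constant. We shall first bound $M(\ve)$ in terms of $b,\iota$ and $R$.

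Suppose that there is no bound. By Lemma \ref{thick}, there is a sequence of such manifolds, with points $y_n$ within distance $C_1$ of $\tilde\Sigma$, and flows $P_n$ of mass $1$ on chains of span at least $r_0$ in $V(y_n,\ve_n)$, such that
\[ M_n=M(\ve_n)\to\infty,\qquad M_n\en(P_n)\leq C. \]
By (ii), the orbit of a point of $\tilde\Sigma$ is $2\iota$-separated. So volume comparison gives condition (2) of Proposition \ref{main}.

Put $k=R-C_1-C_2$, where $C_2$ is a large constant, and write $y=y_n$. Call a vertex $v$ \emph{outer} if $z=v_y(k)$ is at distance more than $C_2$ from $\tilde N_c$. Let $v$ be outer, and let $\eta\in B_y(v,3e^{-k})$. The distance from $\eta_y(t)$ to $\tilde N_c$ is a convex function of $t$. It is at most $C_1$ at $t=0$ and at least $C_2-C$ at $t=k$, and hence is at least $C_2-C$ for all $t\geq k$. The ray from $z$ to $\eta$ stays within distance $C$ of $\eta_y([k,\infty))$. Thus Lemma \ref{flare} applies if $C_2$ is large enough.

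It follows that a random chain meets $B_y(v,e^{-k})$ with probability at most $C\sqrt{\en(P_n)}$. The outer vertices are covered by $C(k)$ such balls. Therefore the probability of containing an outer vertex tends to $0$. Condition $P_n$ on containing none. For large $n$ this at most doubles the energy, and (iii) now gives condition (3) with $Q=ce^{2R}/R^4$. The resulting constant $A$ depends only on $b$ and $\iota$. Since $R-k$ is a constant, this contradicts Proposition \ref{main} if $c$ is small enough.

Proposition \ref{uniform} now gives $\rho$ and $F$. As $\Gamma$ is torsion-free, $\rho$ is faithful and $N'=\hh^3/\rho(\Gamma)$ is a manifold. Take a locally finite, $1$-dense, $\Gamma$-invariant subset of $X$. Keep the values of $F$ at one point of each of its orbits, and extend them equivariantly. Then extend over $X$ by taking barycentres in $\hh^3$, using an invariant partition of unity subordinate to the balls of radius $2$ about these points. The resulting map is continuous, equivariant and at uniformly bounded distance from $F$. Since $N$ and $N'$ are aspherical, it descends to a model map. \qed

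\subsection{Proof of Corollary \ref{B}}
A ball of radius $R$ in $N$ is covered by at most $CAe^{vR}$ unit balls. This is less than $ce^{2R}/R^4$ for some $R$ depending only on $b,\iota,A$ and $v$. So Theorem \ref{A} applies with $\Sigma=N_c=N$.

An embedded ball in $N$ has at least the volume of a ball of the same radius in $\hh^3$. As $v<2$, the injectivity radius of $N$ is bounded above. The same is then true of the target of any model map, whose limit set is consequently the whole sphere. The Kleinian groups of two such targets are conjugate by a quasi-isometry of $\hh^3$, and hence by a quasiconformal map of the sphere. By McMullen \cite[Theorem 2.9]{Mc}, a hyperbolic 3-manifold whose injectivity radius is bounded above on its convex core has no quasiconformal deformation supported on its limit set. So the conjugacy is a M\"obius transformation, which proves the uniqueness.

Finally, let $v>2$, put $a=v-1$, and give $N=\mathbb R^3$ the metric
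\[ dt^2+e^{2t}dx^2+e^{2at}dy^2. \]
It is homogeneous, with curvature in $[-a^2,-1]$. The ball of radius $r$ about the origin lies in the set where $|t|\leq r$, $|x|\leq Ce^{(r-t)/2}$ and $|y|\leq Ce^{a(r-t)/2}$. Its volume is therefore at most $Ce^{vr}$. By Pansu \cite{Pan}, the boundary of $N$ has conformal dimension $1+a>2$, and $N$ is not quasi-isometric to $\hh^3$. \qed

\subsection{Proof of Corollary \ref{D}}
We may assume that $\iota$ is small in terms of $b$. The width of a Heegaard splitting of genus at most $p$ is the total area of finitely many closed minimal surfaces, counted with multiplicity. By Ketover's genus bound \cite{Ke}, their total Euler characteristic is at least $-2p$. By the Gauss equation and the Gauss--Bonnet formula, the width is at most $4\pi p$. Chambers and Liokumovich \cite{CL} showed that a sweepout can be replaced by the level sets of a Morse function, with an arbitrarily small increase in the maximal area. So there is a Morse function $f$ on $N$ whose level sets have area at most $4\pi p+1$.

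Take a maximal $\iota/10$-separated subset of $N$, and join its points at distance at most $\iota/4$. This gives a connected graph $G$ of valence at most $C$. Let $m(x)$ be the median of $f$ on $B(x,\iota/10)$. Say that an edge $xx'$ \emph{covers} $t$ if $t$ lies in the closed interval between $m(x)$ and $m(x')$. In that case $\{f\leq t\}$ and $\{f\geq t\}$ both occupy a definite fraction of $B(x,\iota/2)$. By the relative isoperimetric inequality, $f^{-1}(t)$ has area at least $1/C$ in this ball. Hence each $t$ is covered by at most $w_0$ edges, for an integer $w_0\leq C(p+1)$.

Let $n(w)$ be the largest number of vertices of a tree in $G$, of diameter at most $d$, in which each $t$ is covered by at most $w$ edges. Then $n(0)=1$. Remove from such a tree the path joining two vertices where $m$ is smallest and largest. At most $C(d+1)$ trees remain, and in these each $t$ is covered by at most $w-1$ edges. Thus $n(w)\leq(d+1)(1+Cn(w-1))$, and $n(w_0)$ is bounded by a polynomial in $d$. Applying this to trees of shortest paths, we see that the volume of a ball in $N$ is bounded by a polynomial in its radius, which depends only on $b,\iota$ and $p$. Corollary \ref{B} now applies with $v=1$. \qed

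\begin{thebibliography}{BMNS}

\bibitem[BK]{BK} M. Bonk and B. Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. \textbf{150} (2002).

\bibitem[BS]{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Bo]{Bo} M. Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un CAT$(-1)$-espace}, Enseign. Math. \textbf{41} (1995).

\bibitem[BoK]{BoK} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: The ending lamination conjecture}, Ann. of Math. \textbf{176} (2012).

\bibitem[BMNS]{BMNS} J. Brock, Y. Minsky, H. Namazi and J. Souto, \emph{Bounded combinatorics and uniform models for hyperbolic 3-manifolds}, J. Topol. \textbf{9} (2016).

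\bibitem[Ca]{Ca} J. Cannon, \emph{The combinatorial Riemann mapping theorem}, Acta Math. \textbf{173} (1994).

\bibitem[CL]{CL} G. Chambers and Y. Liokumovich, \emph{Existence of minimal hypersurfaces in complete manifolds of finite volume}, Invent. Math. \textbf{219} (2020).

\bibitem[Cr]{Cr} T. Cremaschi, \emph{Hyperbolization of infinite-type 3-manifolds}, preprint (2019).

\bibitem[HJ]{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, arXiv:2206.10438.

\bibitem[Ka]{Ka} J. Kahn, \emph{A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics}, preprint (2006).

\bibitem[Ke]{Ke} D. Ketover, \emph{Genus bounds for min-max minimal surfaces}, J. Differential Geom. \textbf{112} (2019).

\bibitem[Mc]{Mc} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Stud. \textbf{142}, Princeton University Press, 1996.

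\bibitem[Mi]{Mi} Y. Minsky, \emph{The classification of Kleinian surface groups, I: Models and bounds}, Ann. of Math. \textbf{171} (2010).

\bibitem[OS]{OS} K. Ohshika and T. Soma, \emph{Geometry and topology of geometric limits I}, arXiv:1002.4266.

\bibitem[O]{O} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint (September 2026), github.com/openai/math.

\bibitem[Pan]{Pan} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{14} (1989).

\bibitem[Pau]{Pau} F. Paulin, \emph{Un groupe hyperbolique est d\'etermin\'e par son bord}, J. London Math. Soc. \textbf{54} (1996).

\bibitem[Su]{Su} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, Ann. of Math. Stud. \textbf{97}, Princeton University Press, 1981.

\bibitem[Tu]{Tu} P. Tukia, \emph{On two-dimensional quasiconformal groups}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{5} (1980).

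\end{thebibliography}
\end{document}
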